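\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,stmaryrd,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sph}{\mathbb S}
\newcommand{\B}{\mathbf B}
\newcommand{\C}{\mathbf C}
\newcommand{\M}{\mathbf M}
\newcommand{\Ha}{\mathcal H}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\newcommand{\cur}[1]{\llbracket #1\rrbracket}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\sing}{sing}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Cyl}{Cyl}

\title[Singularities of area-minimizing currents]{Singularities of area-minimizing currents: an integrality estimate for the density ratio, uniqueness of tangent cones, and rectifiability away from branch points of rapid decay}
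\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short proof of a theorem of Krummel and Wickramasekera on the interior singularities of an $n$-dimensional area-minimizing rectifiable current $T$ in $\R^{n+m}$, and sharpen one of its conclusions. There are two results:
\begin{itemize}
\item[1.] Outside a set of Hausdorff dimension at most $n-3$, the tangent cone of $T$ is unique and is a sum of planes. The exceptional set was previously known to be $\Ha^{n-2}$-null.
\item[2.] In any compact set, the singular points at which $T$ does not decay rapidly to a plane form finitely many locally compact, locally $(n-2)$-rectifiable sets.
\end{itemize}
Both rest on one estimate, obtained from an explicit competitor: the distance of the density ratio from the integers is controlled by the squared $L^2$ deviation of $T$ from invariance under dilations and under $n-2$ translations. This estimate replaces the height bound, the graphical approximation over cones, the fine blow-ups and the excess decay lemma of the earlier proofs.
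\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $n,m\ge 2$, and let $T$ be an $n$-dimensional locally area-minimizing rectifiable current in an open set $U\subset\R^{n+m}$. We consider interior points only, and so assume throughout that $\partial T=0$ in $U$. Almgren \cite{Alm} showed that the singular set $\sing T$ has Hausdorff dimension at most $n-2$. For $n=2$, White \cite{Whi} showed that tangent cones are unique. For $n\ge3$, uniqueness at $\Ha^{n-2}$ a.e.\ point was proved in 2023 by Krummel and Wickramasekera \cite{KW1,KW2}, and independently by De~Lellis, Minter and Skorobogatova \cite{DMS}. Much of the length of those proofs is caused by multiplicity. The current need not split into graphs over a nearby cone, and the planes of that cone may cluster at many different scales. The argument given here never has to separate the sheets of $T$.

For an $n$-dimensional subspace $P$, write
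\[
E(Z,P,r)^2=r^{-n-2}\int_{\B_r(Z)}\dist^2(X,Z+P)\,d\|T\|(X).
\]
A set is \emph{locally $(n-2)$-rectifiable} if each of its points has a neighbourhood in which the set is countably $(n-2)$-rectifiable and has finite $\Ha^{n-2}$ measure.

\begin{theorem}\label{main}
Let $T$ be as above.
\begin{itemize}
\item[(a)] There is a set $\mathcal N$ of Hausdorff dimension at most $n-3$, empty if $n=2$, such that $T$ has a unique tangent cone $\C_Z$ at every $Z\in\spt T\setminus\mathcal N$. It has the form $\C_Z=\sum_{j=1}^pq_j\cur{P_j}$, with positive integers $q_j$ and distinct $n$-dimensional planes $P_j$. If $p\ge2$, there is an $(n-2)$-dimensional subspace $V$ such that $P_i\cap P_j=V$ whenever $i\ne j$.
\item[(b)] We can write $\sing T=\mathcal B\cup\mathcal S$ in such a way that:
\begin{itemize}
\item[(i)] $\mathcal B$ and $\mathcal S$ are disjoint;
\item[(ii)] if $K\subset U$ is compact, then $\mathcal S\cap K$ is a finite disjoint union of locally compact, locally $(n-2)$-rectifiable sets;
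\item[(iii)] at each $Z\in\mathcal B$ the tangent cone is unique and is supported on a plane $P_Z$. For each compact $K\subset U$ there are $\alpha_K\in(0,1)$ and $C_K<\infty$ such that every $Z\in\mathcal B\cap K$ has a radius $\sigma_Z>0$ with
\[
E(Z,P_Z,\rho)^2\le C_K(\rho/\sigma)^{2\alpha_K}E(Z,P_Z,\sigma)^2\qquad\text{for }0<\rho\le\sigma\le\sigma_Z;
\]
\item[(iv)] $p\ge2$ at $\Ha^{n-2}$ a.e.\ point of $\mathcal S$.
\end{itemize}
\end{itemize}
\end{theorem}

Parts (a) and (b)(i)--(iii) contain the main theorem of Krummel and Wickramasekera \cite[Theorem~1.1]{KW2}, in which $\mathcal N$ is asserted to be $\Ha^{n-2}$-null. To our knowledge the bound $n-3$ is new. Conclusion (b)(iv) is part of \cite[Theorem~6.2]{KW2}.

The main ingredient is the following estimate. Fix $\varphi\in C^\infty([0,\infty))$ with $\varphi'<0$ on $[0,1)$, $\varphi=0$ on $[1,\infty)$ and $\int_{\R^n}\varphi(|\xi|^2)\,d\xi=1$. Put $R_0=3n$, and let $v^\perp$ be the component of a vector $v$ normal to $T$.

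\begin{theorem}\label{integrality}
Suppose that $\B_{R_0}(0)\subset U$, and let $\theta=\int\varphi(|X|^2)\,d\|T\|$. For any orthonormal vectors $e_1,\dots,e_{n-2}\in\R^{n+m}$,
\[
\dist(\theta,\Z)\le C(n,m)\,(1+\theta)\int_{\B_{R_0}(0)}\Big(|X^\perp|^2+\sum_{j=1}^{n-2}|e_j^\perp|^2\Big)\,d\|T\| .
\]
\end{theorem}

There is no smallness hypothesis and no reference cone. To prove it, we open a hole in $T$ along a one-dimensional slice and fill the hole with the cylindrical cone over that slice. For a suitable slice, the cost is bounded by the right-hand side. The slice is a sum of closed curves on a sphere. Unless each of their lengths is nearly a multiple of $2\pi$, the filling can be improved, contradicting minimality. The curves are treated one at a time, so it does not matter how close they are to one another.

By the monotonicity formula, the right-hand side is controlled by the drop in the density ratio at any $n-1$ points in general position. So, among any such points of integer density $q$, at least one sees the excess of its density ratio over $q$ decrease by a fixed factor. Hence the points where this fails at a given scale lie near an $(n-3)$-dimensional plane, and part (a) follows by counting balls. For part (b) we need in addition a polynomial lower bound for the height of $T$ near points of $\mathcal S$.

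Section~\ref{sec:comparison} discusses earlier work. Theorem~\ref{integrality} is proved in Section~\ref{sec:integrality}, and the decay of the density ratio in Section~\ref{sec:decay}. Section~\ref{sec:plane} establishes the alternative between rapid and slow decay of the height. Theorem~\ref{main} is deduced in Section~\ref{sec:structure}.

\section{The earlier proofs: a brief comparison}\label{sec:comparison}

The proofs in \cite{KW2} and \cite{DMS}, and the extension to semicalibrated currents in \cite{MPSS}, follow a scheme due to Simon \cite{Sim93} and Wickramasekera \cite{Wic}. A height bound relative to a family of disjoint planes splits the current away from the axis of a cone. An induction on the number of planes gives multi-valued graphical approximations. Non-concentration estimates permit a blow-up relative to the cone, and the homogeneous blow-ups are classified. This yields an excess decay lemma under a no-gaps hypothesis, which is then iterated in a covering argument. To verify the hypotheses of that lemma, \cite{KW2} invokes the main theorem of \cite{KW1}, while \cite{DMS} relies on an analysis of center manifolds. We know of no proof along other lines. None of these steps occurs below, and no result of those papers is assumed.

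Several of the ideas we use have clear precedents. Decomposing a slice into closed curves and expanding each in Fourier series is White's method in dimension two \cite{Whi}. Averaging over the centre of a singular radial map comes from the deformation theorem of Federer and Fleming \cite{FF}. The first variation computation in Lemma~\ref{variation} extends one in \cite[Lemma~3.4]{Sim93}. The closest relative of Theorem~\ref{integrality} is in \cite{Sim95}, where Simon uses a \L ojasiewicz inequality on cross-sections to estimate area in multiplicity one classes. Controlling translations by density drops at several points is familiar from \cite{Sim95} and \cite{NV}. The counting in Proposition~\ref{covering} is that of Cheeger and Naber \cite{CN}. The alternative in Section~\ref{sec:plane}, and the idea of proving it with a frequency function measured from a plane, are due to Krummel and Wickramasekera \cite{KW1}. We give a short proof of the version we need, with the density ratio in place of the Dirichlet energy. Morgan's theorem on pairs of planes is also used in \cite{DMS}.

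The earlier method yields some further results which are not part of \cite[Theorem~1.1]{KW2} and which we do not reprove. These include the height bound itself, and the estimate in \cite[Theorem~6.2(v)]{KW2} comparing the excess relative to a non-planar tangent cone at two arbitrary small scales. In place of the latter we obtain a power rate for the density ratio, with a constant depending on the point.

\section{Bounding the distance of the density ratio from the integers}\label{sec:integrality}

\subsection{Notation and preliminaries}

Write $\mu=\|T\|$. Let $\vec T$ be the orienting $n$-vector of $T$, and let $\pi_T$ be the orthogonal projection onto its approximate tangent plane, so that $v^\perp=v-\pi_Tv$. The projections onto a subspace $P$ and onto its complement are $\pi_P$ and $\pi_P^\perp$. Open balls in $\R^{n+m}$ are denoted $\B_r(Z)$, with $\B_r=\B_r(0)$, and those in $\R^{n-1}$ are denoted $B_r(a)$.

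We use without comment the basic theory in \cite{Fed,SimGMT}: the first variation identity $\int\dv_TY\,d\mu=0$, monotonicity, upper semicontinuity of the density $\Theta(T,\cdot)$, slicing, the constancy theorem, existence of tangent cones, and compactness of minimizers with convergence of the mass measures. Beyond this we need three classical results.

\begin{theorem}[{\cite[4.2.25]{Fed}}]\label{cycles}
An integral $1$-cycle is the sum of at most countably many closed Lipschitz curves whose lengths add up to its mass.
\end{theorem}

\begin{theorem}[Almgren {\cite[2.26--2.27]{Alm}}, Morgan \cite{Mor}]\label{strata}
There is a set $\mathcal N_0$ of Hausdorff dimension at most $n-3$, empty if $n=2$, such that at each point of $\spt T\setminus\mathcal N_0$ some tangent cone has the form $\sum_{j=1}^pq_j\cur{P_j}$. Here the $q_j$ are positive integers, and the $P_j$ are distinct planes containing an $(n-2)$-dimensional subspace $V$. For $i\ne j$ we have $P_i\cap P_j=V$, and $P_i\cap V^\perp$, $P_j\cap V^\perp$ are complex lines for some orthogonal complex structure on their span.
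\end{theorem}

This is Almgren's stratification combined with the classification of two-dimensional minimizing cones. We call a cone with these properties \emph{cylindrical}.

\begin{theorem}[Almgren {\cite[3.29]{Alm}}; see {\cite[Theorem~2.4]{DS}}]\label{approx}
For each integer $q\ge1$ there are $\eps_0,\nu_0\in(0,1)$ and $C$, depending on $n,m,q$, with the following property. Let $P$ be an oriented $n$-dimensional subspace and let $\Cyl_r=\{|\pi_PX|<r\}$. Suppose that $T$ has bounded support, is area minimizing without boundary in $\Cyl_4$, and satisfies
\[
\pi_{P\#}T=q\cur{P\cap\Cyl_4},\qquad E:=\int_{\Cyl_4}|\vec T-\vec P|^2\,d\mu<\eps_0 .
\]
Then, over a closed subset of $P\cap\Cyl_1$, $T$ is the graph of a $q$-valued function with Lipschitz constant at most $CE^{\nu_0}$, and the rest of $T\llcorner\Cyl_1$ has mass at most $CE^{1+\nu_0}$.
\end{theorem}

Theorem~\ref{approx} is not needed for Theorem~\ref{main}(a). We use it once, through its immediate consequence
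\begin{equation}\label{quartic}
\int_{\Cyl_1}|\vec T-\vec P|^4\,d\mu\le CE^{1+\nu_0}.
\end{equation}

\subsection{A first variation estimate}

For the rest of this section $T$ and $\theta$ are as in Theorem~\ref{integrality}, and the positive constants $c,C$ depend only on $n,m$. Choose coordinates $X=(x,y)\in\R^{m+2}\times\R^{n-2}$ in which $e_1,\dots,e_{n-2}$ are the $y$-directions. Define
\[
g=(g_0,g_1,\dots,g_{n-2})=(\tfrac12|x|^2,y)\in G:=[0,\infty)\times\R^{n-2}.
\]
Functions on $G$ are also regarded as functions of $X$. We have $\nabla g_0=(x,0)$ and $\nabla g_j=e_j$ for $j\geq 1$. Put
\[
\Delta=\sum_{i=0}^{n-2}|(\nabla g_i)^\perp|^2,\qquad \D=\int_{\B_{R_0}}\Delta\,d\mu .
\]
On $\B_{R_0}$ we have $\Delta\le C(|X^\perp|^2+\sum_j|e_j^\perp|^2)$. It therefore suffices to prove that $\dist(\theta,\Z)\le C(1+\theta)\D$, and we may assume $\D\le1$. Let $Q=[0,7]\times[-3,3]^{n-2}$, and note that $g^{-1}(Q)\subset\B_{R_0-2}$.

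\begin{lemma}\label{variation}
\begin{itemize}
\item[(a)] Let $b\in C^1(G;\R^{n-1})$ be supported in $Q$, and let $u=(2g_0b_0,b_1,\dots,b_{n-2})$. Then
\[
\Big|\int\dv u\,d\mu\Big|\le C\int(|b|+|Db|)\Delta\,d\mu .
\]
\item[(b)] If $f\in C^2(G)$ is supported in $Q$, then
\[
\Big|\int f\,d\mu-2\pi\theta\int_Gf\,dg\Big|\le C\|f\|_{C^2}\D .
\]
\end{itemize}
\end{lemma}

\begin{proof}
(a) Let $Y=\sum_ib_i\nabla g_i$. Since $\dv_T\nabla g_0=2+\sum_{j}|e_j^\perp|^2$,
\[
\dv_TY=b_0\Big(2+\sum_{j}|e_j^\perp|^2\Big)+\sum_{i,k}\partial_kb_i\big(\nabla g_k\cdot\nabla g_i-(\nabla g_k)^\perp\cdot(\nabla g_i)^\perp\big).
\]
The terms without normal components add up to $2b_0+2g_0\partial_0b_0+\sum_j\partial_jb_j=\dv u$. Now use $\int\dv_TY\,d\mu=0$.

(b) The function $\varphi(|X|^2)=\varphi(2g_0+|y|^2)$ is supported in $Q$. Its integral over $G$ is $1/2\pi$, and its integral with respect to $\mu$ is $\theta$. Subtracting a multiple of it, we may assume $\int_Gf=0$.

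Fix smooth functions $\chi_i$ with integral $1$, supported in the sides of $Q$. Let $f_0=f$ and $f_{i+1}=\chi_i(g_i)\int f_i\,dg_i$, so that $f_{n-1}=0$. Let $u_i$ be the primitive of $f_i-f_{i+1}$ in the variable $g_i$, starting from the left end of the $i$th side. Then $u$ is supported in $Q$, $\dv u=f$, and $u_0=0$ on $\{g_0=0\}$. The corresponding $b$ satisfies $\|b\|_{C^1}\le C\|f\|_{C^2}$, so (a) applies.
\end{proof}

\subsection{Closed curves on a sphere}

\begin{lemma}\label{curves}
Let $\gamma:\R/L\Z\to\Sph^{m+1}$ be a Lipschitz curve parametrized by arc length. There is a Lipschitz map $\xi:\R/L\Z\to\R^{m+2}$ with $|\xi|,|\xi'|\le3$ such that
\[
S(\gamma):=\int(|\xi'|^2+|\xi|^2)\,dt=\int(\gamma'\cdot\xi'-\gamma\cdot\xi)\,dt
\]
and
\[
\dist(L,2\pi\Z)\le4(1+L)S(\gamma).
\]
\end{lemma}

\begin{proof}
Let $\xi=\gamma-e^{-|\cdot|}*\gamma$, where the convolution is taken on $\R$. Then $|\xi|,|\xi'|\le3$. Write $\gamma=\sum_kc_ke^{is_kt}$ with $s_k=2\pi k/L$, and put $\lambda_k=s_k^2-1$. The Fourier coefficients of $\xi$ are $\lambda_kc_k/(s_k^2+1)$. Hence both integrals in the statement equal
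\[
L\sum_k\frac{\lambda_k^2}{s_k^2+1}|c_k|^2 .
\]

Let $p\ge0$ be an integer nearest to $L/2\pi$, and let $\delta=|L-2\pi p|\le\pi$. Since $0\le s_p\le2$, we have $\delta/L\le|\lambda_p|\le3\delta/L$. If $|k|\ne p$ then $\big||s_k|-1\big|\ge\pi/L$, and so
\[
|\lambda_p|\le3|\lambda_k|,\qquad \frac{|\lambda_k|}{s_k^2+1}\ge\frac{\big||s_k|-1\big|}{|s_k|+1}\ge\frac1{1+L}.
\]
The conditions $|\gamma|=|\gamma'|=1$ give $\sum|c_k|^2=1$ and $\sum\lambda_k|c_k|^2=0$. Therefore
\[
\frac\delta L\le|\lambda_p|=\Big|\sum_{|k|\ne p}(\lambda_k-\lambda_p)|c_k|^2\Big|\le4\sum_{|k|\ne p}|\lambda_k||c_k|^2\le\frac{4(1+L)}{L}S(\gamma).\qedhere
\]
\end{proof}

\subsection{The competitor}

On $\{x\ne0\}$ we use the coordinates $(g,x/|x|)\in G\times\Sph^{m+1}$. For a.e.\ $a\in Q$, the slice of $T$ by $g$ at $a$ is an integral $1$-cycle \cite[4.3]{Fed}. We regard it as a cycle $\Gamma_a$ in the unit sphere. It is oriented so that
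\begin{equation}\label{slice}
T(\varpi\wedge\vartheta)=\int_Q\Gamma_g(\vartheta)\,\varpi
\end{equation}
for $(n-1)$-forms $\varpi$ supported in the interior of $Q$ and $1$-forms $\vartheta$ on $\Sph^{m+1}$. Let $\ell(a)=\M(\Gamma_a)$. The slice itself has length $|x|\ell(a)$, and the Jacobian of $g$ on $T$ is at most $|x|$. So the coarea formula gives
\begin{equation}\label{coarea}
\int_Qf\ell\,dg\le\int f\,d\mu\qquad\text{for $f\ge0$ supported in $Q$.}
\end{equation}
Decompose $\Gamma_a$ into curves $\gamma_j$ of lengths $L_j$ by Theorem~\ref{cycles}, and put
\[
S(a)=\sum_jS(\gamma_j),\qquad \D_a=\int_{\B_{R_0}}(1+|g-a|^{2-n})\Delta\,d\mu .
\]

Let $a_0=(4,0,\dots,0)$. Fix a smooth non-increasing function $\zeta$ on $[0,\infty)$ which equals $1$ near $0$ and has support in $[0,1)$. Then
\[
\chi(z)=-\frac{\zeta'(|z|)}{(n-1)\,\omega_{n-1}|z|^{n-2}}
\]
is a smooth probability density supported in $B_1(0)\subset\R^{n-1}$.

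\begin{lemma}\label{competitor}
For a.e.\ $a\in B_1(a_0)$,
\begin{equation}\label{gain}
c\,S(a)\le\ell(a)-2\pi\theta+C_1\D_a ,
\end{equation}
where $c$ and $C_1$ depend only on $n,m$.
\end{lemma}

\begin{proof}
Write $z=g-a$ and $\Omega=g^{-1}(B_2(a))$. Then $B_2(a)\subset Q$, and $1\le|x|\le4$ on $\Omega$. Fix a countable $C^1$-dense family of forms on $\Sph^{m+1}$. For a.e.\ $a$ we have
\begin{equation}\label{thin}
\mu(\{|z|<\eps\})=O(\eps^{n-1})\qquad\text{as }\eps\to0,
\end{equation}
and $a$ is a Lebesgue point of $g\mapsto\Gamma_g(\vartheta)$ for every $1$-form $\vartheta$ in the family. Fix such an $a$ for which $\Gamma_a$ is an integral cycle. Put $\eta_\eps=1-\zeta(|z|/\eps)$.

\smallskip\noindent
\textbf{Step 1: opening a hole.} Fix a smooth function $\varrho$ on $[0,\infty)$ with $\varrho(0)=1$, $\varrho'\ge1/4$, and $\varrho(t)=t$ for $t\ge2$. The map
\[
\Psi(g)=a+\varrho(|z|)\,z/|z|
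\]
is a diffeomorphism of $B_2(a)\setminus\{a\}$ onto $B_2(a)\setminus\overline{B_1(a)}$, and is the identity outside $B_2(a)$. Its singular values are at least $1/4$. Its Jacobian is $w=\varrho'(\varrho/|z|)^{n-2}$, and $w\le C|z|^{2-n}$ on $B_2(a)$. Let $\widehat\Psi$ be the map which acts as $\Psi$ on $G$ and as the identity on $\Sph^{m+1}$. Let $T_1=\widehat\Psi_\#(T\llcorner(\Omega\cap\{z\ne0\}))$. We claim that
\begin{equation}\label{mass1}
\M(T_1)\le\int_\Omega w\,d\mu+C\D_a .
\end{equation}

At a point of $\Omega$, split $\R^{n+m}=F\oplus F^\perp$, where $F$ has the orthonormal basis $v_i=\nabla g_i/|\nabla g_i|$, $0\le i\le n-2$. The differential $D\widehat\Psi$ preserves this splitting. If $r$ and $r'$ are the values of $|x|$ at the point and at its image, then $D\widehat\Psi$ is multiplication by $r'/r$ on $F^\perp$. On $F$ it has determinant $(r/r')w$ and a bounded inverse.

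Write $\vec T=\tau_1+\tau_2$, where $\tau_1\in\bigwedge^{n-1}F\otimes F^\perp$, and $\tau_2$ is the sum of the components with at least two factors from $F^\perp$. Then
\[
|\tau_1|^2=\det(\delta_{ik}-v_i^\perp\cdot v_k^\perp)\ge1-\Delta,
\]
so $|\tau_2|^2\le\Delta$. The images of $\tau_1$ and $\tau_2$ under $\bigwedge^nD\widehat\Psi$ are orthogonal. The first has norm $w|\tau_1|$, and the second has norm at most $Cw|\tau_2|$. Hence the Jacobian of $\widehat\Psi$ on $T$ is at most $w\sqrt{1+C\Delta}\le w+Cw\Delta$. This proves \eqref{mass1}.

\smallskip\noindent
\textbf{Step 2: the mass removed.} The vector field
\[
u=\frac{z}{(n-1)|z|^{n-1}}\big(\varrho(|z|)^{n-1}-|z|^{n-1}-\zeta(|z|)\big)
\]
vanishes outside $B_2(a)$. It satisfies $|u|\le C|z|^{3-n}$ and $|Du|\le C|z|^{2-n}$, and
\[
\dv u=w-1+\omega_{n-1}\chi(z)\qquad\text{for }z\neq0 .
\]
Apply Lemma~\ref{variation}(a) to $\eta_\eps u$. We have $|\eta_\eps u|+|D(\eta_\eps u)|\le C|z|^{2-n}$ uniformly in $\eps$, and $\int|D\eta_\eps||u|\,d\mu=O(\eps)$ by \eqref{thin}. Letting $\eps\to0$ gives $|\int\dv u\,d\mu|\le C\D_a$. By Lemma~\ref{variation}(b), $\int\chi(z)\,d\mu\ge2\pi\theta-C\D$. Together with \eqref{mass1}, this yields
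\begin{equation}\label{mass2}
\M(T_1)\le\mu(\Omega)-2\pi\omega_{n-1}\theta+C\D_a .
\end{equation}

\smallskip\noindent
\textbf{Step 3: the boundary of the hole.} Let $\widetilde T=T-T\llcorner\Omega+T_1$. We claim that $\widetilde T+\cur{B_1(a)}\times\Gamma_a$ has no boundary. This is clear away from $\{|z|=1\}$. By density, it is then enough to test with $d(\varpi\wedge\vartheta)$, where $\varpi$ is a $k$-form with compact support in $B_2(a)$ and $\vartheta$ is an $(n-1-k)$-form from our family. Since $\partial T=0$,
\[
\widetilde T(d(\varpi\wedge\vartheta))=\lim_{\eps\to0}T\big(\eta_\eps\,d(\Psi^*\varpi\wedge\vartheta)\big)=-\lim_{\eps\to0}T(d\eta_\eps\wedge\Psi^*\varpi\wedge\vartheta).
\]
The form $d\eta_\eps\wedge\Psi^*\varpi$ is supported in $\{|z|<\eps\}$ and has size $O(\eps^{-1-k})$. If $k\le n-3$, the limit is zero by \eqref{thin}. If $k=n-1$, the form vanishes. In both cases the product current also gives zero, since $\partial\Gamma_a=0$.

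If $k=n-2$, then \eqref{slice} and the Lebesgue point property give
\begin{align*}
\widetilde T(d(\varpi\wedge\vartheta))&=-\Gamma_a(\vartheta)\lim_{\eps\to0}\int d\eta_\eps\wedge\Psi^*\varpi\\
&=\Gamma_a(\vartheta)\int_{B_2(a)\setminus B_1(a)}d\varpi=-\Gamma_a(\vartheta)\int_{B_1(a)}d\varpi .
\end{align*}
This cancels the contribution of $\cur{B_1(a)}\times\Gamma_a$, and the claim follows.

\smallskip\noindent
\textbf{Step 4: filling the hole.} Use $(r,y)=(\sqrt{2g_0},y)$ as coordinates on $B_1(a)$, so that $dg=r\,dr\,dy$. Write $\zeta$ for $\zeta(|z|)$. Let $\xi_j$ be given by Lemma~\ref{curves} for $\gamma_j$. For $0\le\tau\le1/3$ define
\[
\Phi_j(r,y,t)=\big(r\gamma_j(t)-\tau\zeta\,\xi_j(t),\,y\big),\qquad T_2=\sum_j\Phi_{j\#}\cur{B_1(a)\times\R/L_j\Z}.
\]
When $\tau=0$ this is $\cur{B_1(a)}\times\Gamma_a$. Since $\zeta$ has compact support in $B_1(a)$, the boundary of $T_2$ does not depend on $\tau$.

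From the inequality $|v-v'|\le|v|-v\cdot v'/|v|+|v'|^2/(2|v|)$ we get
\begin{gather*}
|\partial_t\Phi_j|\le r-\tau\zeta\,\gamma_j'\cdot\xi_j'+C\tau^2|\xi_j'|^2,\qquad
|\partial_r\Phi_j|\le1-\tau(\partial_r\zeta)\,\gamma_j\cdot\xi_j+C\tau^2|\xi_j|^2,\\
|\partial_{y_i}\Phi_j|\le1+C\tau^2|\xi_j|^2 .
\end{gather*}
The Jacobian of $\Phi_j$ is at most the product of these lengths. As $|\xi_j|,|\xi_j'|\le3$, it is therefore at most
\[
r-\tau\big(\zeta\,\gamma_j'\cdot\xi_j'+r(\partial_r\zeta)\,\gamma_j\cdot\xi_j\big)+C\tau^2(|\xi_j|^2+|\xi_j'|^2).
\]
Integrate, using $\int r\,\partial_r\zeta\,dr=-\int\zeta\,dr$ and Lemma~\ref{curves}, and sum over $j$. We obtain
\[
\M(T_2)\le\omega_{n-1}\ell(a)-\tau S(a)\int\zeta\,dr\,dy+C\tau^2S(a)\le\omega_{n-1}\ell(a)-cS(a),
\]
once $\tau=\tau(n,m)$ is fixed small enough.

By Step~3, $T_1+T_2-T\llcorner\Omega$ is an integer rectifiable cycle with compact support in $\B_{R_0}$. Minimality gives $\mu(\Omega)\le\M(T_1)+\M(T_2)$. In view of \eqref{mass2}, this is \eqref{gain}.
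\end{proof}

\begin{proof}[Proof of Theorem~\ref{integrality}]
Average over $a$ with the density $\chi(a-a_0)$. By \eqref{coarea} and Lemma~\ref{variation}(b), the mean of $\ell(a)$ is at most $2\pi\theta+C\D$. Since $|z|^{2-n}$ is locally integrable on $\R^{n-1}$, the mean of $\D_a$ is at most $C\D$. So there is a point $a$ satisfying both \eqref{gain} and
\[
\ell(a)-2\pi\theta+(C_1+1)\D_a\le C\D .
\]
The two inequalities give first $S(a)+\D_a\le C\D$, and then $|\ell(a)-2\pi\theta|\le C\D$. In particular $L_j\le\ell(a)\le C(1+\theta)$. By Lemma~\ref{curves},
\[
\dist(2\pi\theta,2\pi\Z)\le C\D+\sum_j\dist(L_j,2\pi\Z)\le C\D+C(1+\theta)S(a)\le C(1+\theta)\D .\qedhere
\]
\end{proof}

\section{Decay of the density ratio away from a small set}\label{sec:decay}

Fix an integer $q\ge1$. From now on constants may also depend on $q$. Put $\Lambda=50n$ and $\psi=-2\varphi'$, and define
\[
W(Z,r)=r^{-n}\int\varphi\big(|X-Z|^2/r^2\big)\,d\mu-q .
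\]
The first variation identity for the field $\varphi(|X-Z|^2/r^2)(X-Z)$ is the monotonicity formula
\begin{equation}\label{mono}
r\,\partial_rW(Z,r)=r^{-n-2}\int\psi\big(|X-Z|^2/r^2\big)\,|(X-Z)^\perp|^2\,d\mu .
\end{equation}
As $r\to0$, $W(Z,r)$ decreases to $\Theta(T,Z)-q$. Integrating \eqref{mono} over $[3r/2,2r]$ gives
\begin{equation}\label{drop}
r^{-n-2}\int_{\B_r(Z)}|(X-Z)^\perp|^2\,d\mu\le C\big(W(Z,2r)-W(Z,r)\big).
\end{equation}

We call $(Z,R)$ \emph{admissible} if $\overline{\B_R(Z)}\subset U$, $\Theta(T,Z)\ge q$ and $W(Z,R)\le1/2$. In that case $0\le W(Z,r)\le1/2$ for $r\le R$, and $\mu(\B_r(Z))\le Cr^n$ for $r\le R/2$. If $R_0r\le R$, Theorem~\ref{integrality} becomes
\begin{equation}\label{key}
W(Z,r)\le Cr^{-n}\int_{\B_{R_0r}(Z)}\Big(r^{-2}|(X-Z)^\perp|^2+\sum_{j=1}^{n-2}|e_j^\perp|^2\Big)\,d\mu .
\end{equation}

\begin{lemma}\label{spread}
For each $\rho\in(0,1)$ there is $\delta=\delta(n,m,q,\rho)\in(0,1)$ with the following property. Suppose that $(Z_i,\Lambda r)$ is admissible for $0\le i\le n-2$, that $|Z_i-Z_l|\le r$ for all $i,l$, and that each $Z_i$ with $i\ge1$ has distance at least $\rho r$ from the affine span of $Z_0,\dots,Z_{i-1}$. Then $W(Z_i,r)\le(1-\delta)W(Z_i,\Lambda r)$ for at least one $i$.
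\end{lemma}

\begin{proof}
Let $e_1,\dots,e_{n-2}$ be an orthonormal basis of the span of the vectors $Z_l-Z_0$. Each $re_j$ is a combination of these vectors with coefficients bounded by $C(\rho)$. Since $Z_l-Z_0=(X-Z_0)-(X-Z_l)$, the integrand in \eqref{key} at $Z=Z_i$ is at most $C(\rho)r^{-2}\sum_l|(X-Z_l)^\perp|^2$. Also $\B_{R_0r}(Z_i)\subset\B_{(R_0+1)r}(Z_l)$. So \eqref{drop} gives
\[
w:=\max_iW(Z_i,r)\le C(\rho)\sum_{l=0}^{n-2}\big(W(Z_l,\Lambda r)-W(Z_l,r)\big).
\]
If the conclusion fails for every $i$, then $w>0$ and each term of the sum is less than $\delta w/(1-\delta)$. This is impossible for small $\delta$.
\end{proof}

\begin{proposition}\label{covering}
For each $\kappa\in(0,1)$ there are $\beta\in(0,1)$ and $C$, depending on $n,m,q,\kappa$, with the following property. Let $\Sigma$ be a set of diameter at most $1$ such that $(Z,1)$ is admissible for all $Z\in\Sigma$. Then for every $r\in(0,1]$, the set
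\[
\{Z\in\Sigma:W(Z,r)>r^\beta\}
\]
is a union of at most $Cr^{3-n-\kappa}$ sets of diameter at most $r$.
\end{proposition}

\begin{proof}
Let $\rho\le1/\Lambda$ be chosen below, let $\delta$ be given by Lemma~\ref{spread}, and put $r_k=\rho^k$. Call an index $k\ge1$ \emph{slow at $Z$} if $W(Z,r_k)>(1-\delta)W(Z,r_{k-1})$.

Let $\Sigma'\subset\Sigma$ have diameter at most $r_k$. It can be split into at most $C_0\rho^{-n-m}$ sets of diameter at most $r_{k+1}$, where $C_0=C_0(n,m)$. Suppose now that $k$ is slow at every point of $\Sigma'$. By Lemma~\ref{spread}, we cannot select $n-1$ points of $\Sigma'$ in succession, each at distance at least $r_{k+1}$ from the affine span of the earlier ones. So $\Sigma'$ lies within $r_{k+1}$ of an affine subspace of dimension $n-3$; if $n=2$, it is empty. In this case $C_0\rho^{3-n}$ sets suffice.

Choose $\rho$ so that $2C_0\le\rho^{-\kappa/2}$, and let $\epsilon=\kappa/(2m+6)$. Define $\beta$ by $(1-\delta)^\epsilon=\rho^{2\beta}$, decreasing $\delta$ if necessary so that $\beta<1$. The assertion is trivial for $r>\rho$, so let $r_{j+1}<r\le r_j$ with $j\ge1$. If at least $\epsilon j$ of the indices $1,\dots,j$ are not slow at $Z$, then
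\[
W(Z,r)\le W(Z,r_j)\le(1-\delta)^{\epsilon j}=r_j^{2\beta}\le r^\beta .
\]
Sort the remaining points of $\Sigma$ into at most $2^j$ classes, according to which of the indices $1,\dots,j$ are slow. Split each class into sets of diameter at most $r_1$, and then subdivide for $k=1,\dots,j$ as above. The resulting sets have diameter at most $r_{j+1}$, and their number is at most
\[
C(2C_0)^j\rho^{(3-n)j-(m+3)\epsilon j}\le Cr^{3-n-\kappa}.\qedhere
\]
\end{proof}

The next lemma is standard (see \cite{Whi}).

\begin{lemma}\label{unique}
If $(Z,R)$ is admissible and $W(Z,r)=O(r^\beta)$ as $r\to0$ for some $\beta>0$, then $T$ has a unique tangent cone at $Z$.
\end{lemma}

\begin{proof}
Take $Z=0$ and let $\Pi(X)=X/|X|$. The Jacobian of $\Pi$ on $T$ is $|X^\perp|/|X|^{n+1}$. By the Cauchy--Schwarz inequality and \eqref{drop} on dyadic annuli,
\[
\M\big(\Pi_\#(T\llcorner(\B_r\setminus\B_s))\big)\le C\sum_{k\ge0}W(0,2^{1-k}r)^{1/2}=O(r^{\beta/2})\qquad(0<s<r).
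\]
The boundary of this current is $\Pi_\#\partial(T\llcorner\B_r)-\Pi_\#\partial(T\llcorner\B_s)$. Hence $\Pi_\#\partial(T\llcorner\B_r)$ converges as $r\to0$. Its limit equals $\partial(\C\llcorner\B_1)$ for every tangent cone $\C$, and this determines $\C$.
\end{proof}

\section{Rapid and slow decay towards a plane}\label{sec:plane}

\subsection{Identities for the height}

Let $(Z,R)$ be admissible. We translate $Z$ to $0$ and omit it from the notation. Write $\varphi_r$, $\psi_r$, $\psi'_r$ for the values of $\varphi$, $\psi$, $\psi'$ at $|X|^2/r^2$. For an orthogonal projection $A$ of $\R^{n+m}$, put
\[
H_A(r)=r^{-n-2}\int\psi_r|AX|^2\,d\mu,\qquad I_A(r)=-r^{-n-2}\int\psi_r\,AX\cdot X^\perp\,d\mu .
\]
Let $h(r)=h(Z,r)$ be the minimum of $H_A(r)$ over all $A=\pi_P^\perp$, with $P$ an $n$-dimensional subspace. This function is continuous in $(Z,r)$ and locally Lipschitz in $r$. Wherever $h'(r)$ exists, it equals $H_A'(r)$ for a minimizing $A$.

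\begin{lemma}\label{identities}
For $r\le R/2$,
\begin{gather}
I_A^2\le H_A\cdot rW',\label{CS}\\
r^{-n}\int\varphi_r\tr(A\pi_T)\,d\mu=H_A+I_A,\label{outer}\\
rH_A'=2I_A-2r^{-n-4}\int\psi_r'|AX|^2|X^\perp|^2\,d\mu,\label{Hprime}\\
|I_A|+|rH_A'|\le C\sqrt{H_A(r)W(2r)}+CW(2r).\label{Hbound}
\end{gather}
Moreover, there is $C_2\ge1$ such that, if $s,t\le R/2$ and $\Lambda^{-1}\le s/t\le\Lambda$, then
\begin{equation}\label{compare}
H_A(s)\le C_2\big(H_A(t)+W(2\max\{s,t\})\big).
\end{equation}
The last inequality also holds with $h$ in place of $H_A$.
\end{lemma}

\begin{proof}
Inequality \eqref{CS} follows from \eqref{mono} and the Cauchy--Schwarz inequality. Identity \eqref{outer} is the first variation identity for $\varphi_rAX$. The first variation identity for $\psi_r|AX|^2X$ reads
\[
\int\Big((n+2)\psi_r+2\psi_r'\frac{|X|^2}{r^2}\Big)|AX|^2\,d\mu=\int\Big(2\psi_r\,AX\cdot X^\perp+2\psi_r'\frac{|X^\perp|^2}{r^2}|AX|^2\Big)\,d\mu .
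\]
Its left side is $-r^{n+3}H_A'$, which gives \eqref{Hprime}. Then \eqref{Hbound} follows using \eqref{drop}. In particular $|rH_A'|\le C(H_A+W(2r))$, and Gronwall's inequality gives \eqref{compare}. For the statement about $h$, take $A$ minimizing at radius $t$.
\end{proof}

\begin{lemma}\label{flat}
There is $\nu=\nu(n,m,q)>0$ such that the following holds. Let $\Lambda r\le R$, let $A=\pi_P^\perp$ with $\dim P=n$, and let $\E=H_A(r)+W(\Lambda r)$. Then
\[
|I_A(r)-2W(r)|+|rH_A'(r)-4W(r)|\le C\E^{1+\nu}.
\]
\end{lemma}

\begin{proof}
Take $r=1$. The left side is bounded, so we may assume that $\E$ is small. By \eqref{compare}, $H_A(\Lambda/2)\le C\E$. Since $\mu(\B_t(X))\ge\omega_nt^n$ for $X\in\spt T$, we deduce that
\begin{equation}\label{height}
\int_{\B_{25}}|AX|^2\,d\mu\le C\E,\qquad |AX|^{n+2}\le C\E\quad\text{on }\spt T\cap\B_{12}.
\end{equation}
By \eqref{Hprime}, \eqref{height} and \eqref{drop}, $|H_A'(1)-2I_A(1)|\le C\E^{1+2/(n+2)}$. It remains to compare $I_A$ with $2W$.

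By \eqref{height}, the current $T_0=T\llcorner(\B_{12}\cap\Cyl_{10})$ has no boundary in $\Cyl_{10}$. It is area minimizing there, because $\B_{12}$ is convex. By the constancy theorem, $\pi_{P\#}T_0$ is an integer multiple of $\cur{P\cap\Cyl_{10}}$. For small $\E$ that integer is $\pm q$. Indeed, along any sequence with $\E\to0$, a subsequence of the currents converges in $\B_{12}$, together with the mass measures, to a multiple of $\cur P$. This multiple is $\pm q$ because $W(1)\to0$.

Orient $P$ so that the integer is $q$. For $t\le8$ we then have
\[
q=t^{-n}\int\varphi(|\pi_PX|^2/t^2)\,\vec T\cdot\vec P\,d\|T_0\|,
\]
and therefore
\begin{equation}\label{massid}
t^nW(t)=\int\Big[\varphi\Big(\frac{|X|^2}{t^2}\Big)-\varphi\Big(\frac{|\pi_PX|^2}{t^2}\Big)+\frac12\varphi\Big(\frac{|\pi_PX|^2}{t^2}\Big)|\vec T-\vec P|^2\Big]d\|T_0\| .
\end{equation}
Taking $t=8$ and using $W(8)\le\E$ and \eqref{height}, we find that $\int_{\Cyl_4}|\vec T-\vec P|^2\,d\|T_0\|\le C\E$. By \eqref{quartic}, it follows that $\int_{\Cyl_1}|\vec T-\vec P|^4\,d\|T_0\|\le C\E^{1+\nu_0}$.

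Now take $t=1$. In terms of the principal angles between $P$ and the tangent plane, one checks that $|\vec T-\vec P|^2=\tr(A\pi_T)+O(|\vec T-\vec P|^4)$. So the integrand in \eqref{massid}, which vanishes outside $\Cyl_1$, equals
\[
-\tfrac12\psi_1|AX|^2+\tfrac12\varphi_1\tr(A\pi_T)+O\big(|AX|^4+|\vec T-\vec P|^4\big).
\]
By \eqref{outer} and \eqref{height}, $W(1)=\frac12I_A(1)+O(\E^{1+\nu})$ with $\nu=\min\{\nu_0,2/(n+2)\}$.
\end{proof}

\subsection{The alternative}

From now on, except in the proof of Theorem~\ref{main}(a), $\beta$ is the exponent given by Proposition~\ref{covering} for $\kappa=1/2$.

\begin{proposition}\label{alternative}
There are $\eta,\eps,\alpha\in(0,1/2)$ and $C$, depending on $n,m,q$, such that the following hold whenever $(Z,\Lambda r_0)$ is admissible and $W(Z,\Lambda r_0)\le\eps$.
\begin{itemize}
\item[(a)] If $W(Z,\Lambda r_0)<\eta\,h(Z,r_0)$, then
\[
h(Z,r)\ge(r/r_0)^{\beta/4}h(Z,r_0)\qquad\text{for all }r\le r_0 .
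\]
\item[(b)] If $W(Z,\Lambda r)\ge\eta\,h(Z,r)$ for all $r\le r_0$, then $T$ has a unique tangent cone $q\cur P$ at $Z$, and
\[
E(Z,P,\rho)^2\le C(\rho/\sigma)^{2\alpha}E(Z,P,\sigma)^2\qquad\text{for }0<\rho\le\sigma\le r_0 .
\]
\end{itemize}
\end{proposition}

\begin{proof}
Take $Z=0$. We choose $\eta$ small, and then $\eps$ small depending on $\eta$.

(a) Let $N=W/h$. We first show that, for $s\le r_0$,
\begin{equation}\label{persist}
\text{if $h(r)>0$ and $W(\Lambda r)\le h(r)$ on $[s,r_0]$, then $N\le2\eta$ on $[s,r_0]$.}
\end{equation}
Consider a radius $r\in[s,r_0]$ at which $h$ is differentiable and $N\ge\eta$. Apply Lemma~\ref{flat} with a minimizing $A$, so that $\E\le2h$. Since $h\le W/\eta$, we get
\[
|I_A-2W|\le\varsigma h,\qquad rh'\le4W+\varsigma h,\qquad\text{where }\varsigma=C(W/\eta)^\nu .
\]
For small $\eps$ we have $\varsigma\le\eta/2$. By \eqref{CS}, $h\,rW'\ge I_A^2\ge4W^2-4\varsigma Wh$. Thus
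\[
r(\log W)'\ge4N-4\varsigma\ge2\eta,\qquad r(\log h)'\le4N+\varsigma .
\]
The first of these gives $r(W^\nu)'\ge2\nu\eta W^\nu$, and together they give
\[
r(\log N)'\ge-5\varsigma\ge-C(\eta)\,r(W^\nu)' .
\]
So $\log N+C(\eta)W^\nu$ is non-decreasing on each subinterval of $[s,r_0]$ where $N\ge\eta$. Choose $\eps$ with $C(\eta)\eps^\nu\le\log2$. Since $N(r_0)<\eta$, \eqref{persist} follows.

Next let $r_k=\Lambda^{-k}r_0$, and require $8C_2^2\eta\le1$. We prove by induction that
\begin{equation}\label{induct}
h(r_k)>0\quad\text{and}\quad W(\Lambda r_k)\le4C_2\eta\,h(r_k).
\end{equation}
This holds for $k=0$. Suppose that it holds for the indices $0,\dots,k$. If $l\le k$ and $r\in[r_{l+1},r_l]$, then \eqref{compare} gives $h(r_l)\le C_2h(r)+\frac12h(r_l)$. Hence
\begin{equation}\label{doubling}
0<h(r_l)\le2C_2h(r),\qquad W(\Lambda r)\le W(\Lambda r_l)\le8C_2^2\eta\,h(r)\le h(r).
\end{equation}
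So \eqref{persist} applies with $s=r_{k+1}$, and
\[
W(\Lambda r_{k+1})=W(r_k)\le2\eta\,h(r_k)\le4C_2\eta\,h(r_{k+1}).
\]
This proves \eqref{induct}, and with it $W(\Lambda r)\le8C_2^2\eta\,h(r)$ for all $r\le r_0$. By \eqref{Hbound}, $rh'\le C\sqrt\eta\,h$ for a.e.\ $r\le r_0$. Choose $\eta$ so that $C\sqrt\eta\le\beta/4$, and integrate.

(b) With a minimizing $A$, we now have $\E\le2W(\Lambda r)/\eta$ in Lemma~\ref{flat}. For small $\eps$ that lemma gives
\[
rh'(r)\ge4W(r)-W(\Lambda r)\qquad\text{for a.e. }r\le r_0 .
\]
Integrating over $[\tau r,r]$ with $\tau=e^{-1/\eta}$, we obtain
\[
\eta^{-1}W(\Lambda r)\ge h(r)\ge\eta^{-1}\big(4W(\tau r)-W(\Lambda r)\big).
\]
That is, $W(\tau r)\le\frac12W(\Lambda r)$. Define $\alpha$ by $(\tau/\Lambda)^{2\alpha}=1/2$. Then
\begin{equation}\label{Wdecay}
W(\rho)\le2(\rho/\sigma)^{2\alpha}W(\sigma)\qquad\text{for }0<\rho\le\sigma\le\Lambda r_0 .
\end{equation}
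So the density at $0$ is $q$, and the tangent cone is unique by Lemma~\ref{unique}. Since $h(r)\le W(\Lambda r)/\eta\to0$, the cone is $q\cur P$ for some oriented plane $P$.

Let $A=\pi_P^\perp$, so that $H_A(r)\to0$ as $r\to0$. For $\rho\le r_0$ put $M=\sup_{(0,2\rho]}H_A$. Integrating \eqref{Hbound} from $0$ and using \eqref{Wdecay} gives $M\le C\sqrt{MW(4\rho)}+CW(4\rho)$. Hence
\begin{equation}\label{EW}
E(0,P,\rho)^2\le CM\le CW(4\rho).
\end{equation}
For the opposite bound, apply \eqref{key} with $e_1,\dots,e_{n-2}\in P$. For $v\in P$ we have $|v^\perp|^2\le|v|^2\tr(A\pi_T)$, and $|X^\perp|\le|AX|+|(\pi_PX)^\perp|$. Together with the Caccioppoli inequality for stationary varifolds \cite[Lemma~22.2]{SimGMT}, this gives
\begin{equation}\label{WE}
W(\sigma/2R_0)\le C\sigma^{-n}\int_{\B_{\sigma/2}}\big(\sigma^{-2}|AX|^2+\tr(A\pi_T)\big)\,d\mu\le CE(0,P,\sigma)^2 .
\end{equation}
If $\rho\le\sigma/8R_0$, the required estimate follows from \eqref{EW}, \eqref{Wdecay} and \eqref{WE}. If $\sigma/8R_0<\rho\le\sigma$, it is trivial.
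\end{proof}

\section{Uniqueness of tangent cones and rectifiability of the set of slow decay}\label{sec:structure}

\subsection{Uniqueness of tangent cones}

This part does not use Section~\ref{sec:plane}.

\begin{proof}[Proof of Theorem~\ref{main}(a)]
Let $\mathcal N_q'$ be the set of points $Z$ of density $q$ for which there is no $\beta>0$ with $W(Z,r)=O(r^\beta)$. The points of density $q$ form a countable union of sets $\Sigma$, each of which satisfies the hypothesis of Proposition~\ref{covering} after a rescaling. Fix one of them. Fix $\kappa\in(0,1)$, let $\beta$ be the corresponding exponent, and put
\begin{equation}\label{Fk}
F_k=\{Z\in\Sigma:W(Z,2^{-k})>2^{-k\beta}\}.
\end{equation}
By Proposition~\ref{covering}, the set of points lying in infinitely many $F_k$ has Hausdorff dimension at most $n-3+\kappa$, and is empty if $n=2$. By monotonicity of $W$, it contains $\Sigma\cap\mathcal N_q'$. Since $\kappa$ is arbitrary, $\mathcal N_q'$ has dimension at most $n-3$, and is empty if $n=2$.

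Let $\mathcal N=\mathcal N_0\cup\bigcup_{q\ge1}\mathcal N_q'$. At a point of $\spt T\setminus\mathcal N$ some tangent cone is cylindrical, so the density is an integer. By Lemma~\ref{unique} there is no other tangent cone.
\end{proof}

\subsection{Lipschitz graphs}

For a cone $\C$, let $H_A(\C)$ and $h(\C)$ be the quantities of Section~\ref{sec:plane} computed for $\C$ at its vertex. They do not depend on the radius.

\begin{lemma}\label{cone}
Let $\C=\sum_jq_j\cur{P_j}$ be a cylindrical cone of density $q$, with $V$ as in Theorem~\ref{strata}. Then for all $v\in\R^{n+m}$,
\[
h(\C)\dist^2(v,V)\le C\sum_jq_j|\pi_{P_j}^\perp v|^2 .
\]
\end{lemma}

\begin{proof}
We may assume that $v\perp V$, and that $\C$ is not a plane. The projection onto a complex line commutes with multiplication by unit complex numbers. So, by Theorem~\ref{strata}, $|\pi_{P_1}^\perp v'|$ takes a constant value $t_j\le1$ on the unit vectors $v'\in P_j\cap V^\perp$. Testing with the plane $P_1$ shows that $h(\C)\le C\max_jt_j^2$. On the other hand, for each $j$,
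\[
t_j|v|\le t_j|\pi_{P_j}v|+|\pi_{P_j}^\perp v|=|\pi_{P_1}^\perp\pi_{P_j}v|+|\pi_{P_j}^\perp v|\le|\pi_{P_1}^\perp v|+2|\pi_{P_j}^\perp v|.\qedhere
\]
\end{proof}

\begin{lemma}\label{graph}
For each $c_0>0$ there is $s_0=s_0(n,m,q,c_0)>0$ with the following property. Let $s\le s_0$, and let $F\subset U\setminus\mathcal N_0$ have diameter at most $s/4$. Suppose that for every $Z\in F$ the pair $(Z,2s)$ is admissible, and
\[
W(Z,r)\le(2r)^\beta\quad\text{for all }r\le2s,\qquad h(Z,s)\ge c_0s^{\beta/4}.
\]
Then the tangent cone at each point of $F$ is unique and is not a plane. Moreover, $F$ lies in finitely many $(n-2)$-dimensional Lipschitz graphs, and $\Ha^{n-2}(F)\le C(n,m)s^{n-2}$.
\end{lemma}

\begin{proof}
Let $Z\in F$. By Lemma~\ref{unique} and Theorem~\ref{strata}, the tangent cone $\C_Z=\sum_jq_j\cur{P_j}$ is unique and cylindrical, and its density is $q$. Let $V_Z$ be the associated $(n-2)$-dimensional subspace. Integrating \eqref{Hbound} gives, for every orthogonal projection $A$,
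\begin{equation}\label{rate}
|H_A(Z,r)-H_A(\C_Z)|+|I_A(Z,r)|\le Cr^{\beta/2}\qquad\text{for }r\le s .
\end{equation}
Hence $h(\C_Z)\ge c_0s^{\beta/4}-Cs^{\beta/2}\ge\frac12c_0s^{\beta/4}$ if $s_0$ is small. In particular $\C_Z$ is not a plane.

Let $Z'$ be another point of $F$, and put $r=|Z'-Z|$ and $v=(Z'-Z)/r$. With $A$ the projection onto the line spanned by $v$, identity \eqref{outer} reads
\[
r^{-n}\int\varphi\big(|X-Z|^2/r^2\big)|v^\perp|^2\,d\mu=q+W(Z,r)-H_A(Z,r)-I_A(Z,r).
\]
For the cone, the same identity reads $\sum_jq_j|\pi_{P_j}^\perp v|^2=q-H_A(\C_Z)$. Since $rv=(X-Z)-(X-Z')$, \eqref{drop} shows that the integral on the left is at most $C(W(Z,2r)+W(Z',4r))\le Cr^\beta$. By Lemma~\ref{cone} and \eqref{rate},
\[
\tfrac12c_0s^{\beta/4}\dist^2(v,V_Z)\le C\sum_jq_j|\pi_{P_j}^\perp v|^2\le Cs^{\beta/2}.
\]
Thus $\dist(v,V_Z)\le1/4$ if $s_0$ is small.

Divide $F$ into at most $C(n,m)$ parts, on each of which $\|\pi_{V_Z}-\pi_V\|\le1/4$ for a single $(n-2)$-dimensional subspace $V$. Any two points of one part satisfy $|\pi_V^\perp(Z'-Z)|\le\frac12|Z'-Z|$. So each part is a graph with Lipschitz constant at most $1$ over a subset of $V$ of diameter at most $s/4$.
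\end{proof}

\subsection{The structure theorem}

\begin{theorem}\label{structure}
Let $q\ge1$, and let $\eps,\alpha,C$ be as in Proposition~\ref{alternative}. The set $\{Z\in U:q\le\Theta(T,Z)<q+\eps\}$ is a disjoint union $\mathcal B_q\cup\mathcal S_q$, where:
\begin{itemize}
\item[(i)] $\mathcal S_q$ is relatively open in this set, locally compact and locally $(n-2)$-rectifiable, and at $\Ha^{n-2}$ a.e.\ point of $\mathcal S_q$ the tangent cone is not a plane;
\item[(ii)] each $Z\in\mathcal B_q$ satisfies the conclusion of Proposition~\ref{alternative}(b) for some $r_0>0$.
\end{itemize}
\end{theorem}

\begin{proof}
Let $O$ be the set of $Z\in U$ for which there is $r_0>0$ with
\begin{equation}\label{open}
\overline{\B_{\Lambda r_0}(Z)}\subset U,\qquad W(Z,\Lambda r_0)<\min\{\eps,\,\eta\,h(Z,r_0)\}.
\end{equation}
This set is open. Let $\mathcal S_q=O\cap\{\Theta(T,\cdot)\ge q\}$. It is locally compact, and its points have density less than $q+\eps$. Let $\mathcal B_q$ consist of the other points with density in $[q,q+\eps)$. If $Z\in\mathcal B_q$, then $W(Z,\Lambda r)<\eps$ for all small $r$. Since $Z\notin O$, Proposition~\ref{alternative}(b) applies. This proves (ii).

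Let $Z_0\in\mathcal S_q$, with $r_0$ as in \eqref{open}, and rescale so that $\Lambda r_0=1$. Let $\Sigma$ be the intersection of $\mathcal S_q$ with a ball about $Z_0$ of diameter at most $1$. Take the ball so small that, throughout it, \eqref{open} holds with the same $r_0$ and $h(Z,r_0)\ge\frac12h(Z_0,r_0)$. By Proposition~\ref{alternative}(a), there is $c_0>0$ such that
\[
h(Z,r)\ge c_0r^{\beta/4}\qquad\text{for all }Z\in\Sigma\text{ and }r\le r_0 .
\]
Choose $k_0$ with $2^{-k_0}\le\min\{r_0,s_0\}$, where $s_0$ is given by Lemma~\ref{graph}. Define $F_k$ by \eqref{Fk} for $k>k_0$, and let $F_{k_0}=\Sigma$. For $k\ge k_0$ put
\[
F_k'=F_k\setminus\Big(\mathcal N_0\cup\bigcup_{l>k}F_l\Big).
\]
By Proposition~\ref{covering} with $\kappa=1/2$, the points lying in infinitely many $F_k$ form an $\Ha^{n-2}$-null set. So the sets $F_k'$ cover $\Ha^{n-2}$ almost all of $\Sigma$.

If $Z\in F_k'$, then $W(Z,r)\le(2r)^\beta$ for $r\le2^{-k-1}$. So Lemma~\ref{graph}, with $s=2^{-k-2}$, applies to every subset of $F_k'$ of diameter at most $2^{-k-4}$. The set $F_{k_0}'$ is a finite union of such subsets. For $k>k_0$, Proposition~\ref{covering} shows that $F_k'$ is a union of at most $C2^{k(n-5/2)}$ of them. Therefore
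\[
\Ha^{n-2}(\Sigma)\le\Ha^{n-2}(F_{k_0}')+C\sum_{k>k_0}2^{k(n-5/2)}2^{-k(n-2)}<\infty .
\]
Lemma~\ref{graph} also shows that each $F_k'$ lies in finitely many Lipschitz graphs, and that the tangent cones at its points are not planes. This proves (i).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(b)]
Write $\eps_q,\alpha_q,C_q$ for the constants in Theorem~\ref{structure}, and let
\[
\mathcal R_q=\{Z\in U:q+\eps_q\le\Theta(T,Z)<q+1\}.
\]
By upper semicontinuity of the density, $\mathcal R_q$ is locally compact. Its points have non-integer density, so they are singular and belong to $\mathcal N_0$. In particular $\Ha^{n-2}(\mathcal R_q)=0$. Every point of $\spt T$ lies in exactly one of the sets $\mathcal B_q$, $\mathcal S_q$, $\mathcal R_q$, $q\ge1$. Put
\[
\mathcal B=\sing T\cap\bigcup_{q\ge1}\mathcal B_q,\qquad\mathcal S=\sing T\setminus\mathcal B .
\]
Then (i) holds, and (iv) follows from Theorem~\ref{structure}(i).

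Let $K\subset U$ be compact. The density is bounded on $K$, say by $q_K\ge1$. So $\mathcal S\cap K$ is the disjoint union of the sets $\mathcal S_q\cap\sing T\cap K$ and $\mathcal R_q\cap K$ with $q\le q_K$. Since $\sing T\cap K$ is compact, each of these sets is locally compact. Each is also locally $(n-2)$-rectifiable. This proves (ii). Finally, (iii) follows from Theorem~\ref{structure}(ii), with $\alpha_K=\min_{q\le q_K}\alpha_q$ and $C_K=\max_{q\le q_K}C_q$.
\end{proof}

\end{document}
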